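\documentclass[11pt]{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\drm}{\mathrm d}

\title{\bfseries Relaxation to the ground state for a nonlinear Schr\"odinger equation on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a conservative nonlinear Schr\"odinger equation on a compact domain can relax to its ground state. For $i\partial_tu+\partial_x^2u=(|u|^2-1)^pu$ on the circle with $p$ a large even integer, we construct at every energy above the minimum a solution of unit mass which converges uniformly to the constant $1$. The whole excess of energy escapes to infinite frequencies, at the exact rate $t^{1/(p-1)}$, so the orbit is not relatively compact in the energy space. The proof combines a random choice of an infinite chain of resonances with uniform in time estimates on the flow linearized along this chain.
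\end{abstract}

\section{Introduction}

We study the nonlinear Schr\"odinger equation
\begin{equation}\tag{NLS}\label{NLS}
i\partial_tu+\partial_x^2u=(|u|^2-1)^pu
\end{equation}
on the circle $\T=\R/2\pi\Z$ with its normalized measure, for an even integer $p$. This equation is globally well-posed in $H^1(\T)$ and conserves the mass and the energy
\[
M(u)=\int_\T|u|^2,\qquad E(u)=\int_\T|\partial_xu|^2+\frac{1}{p+1}\int_\T(|u|^2-1)^{p+1}.
\]
For $p\ge8$, the minimizers of the energy at mass one are the constants of modulus one. We ask whether a solution with a larger energy can converge to such a \emph{ground state}.

\smallskip

Such a relaxation is a classical prediction for non-integrable waves in a bounded domain. In the scenario of \textsc{Zakharov}, \textsc{Pushkarev}, \textsc{Shvets} and \textsc{Yan'kov} \cite{ZPSY}, the mass ends up in the minimizer of the energy, while the remaining energy is stored in fluctuations of vanishing amplitude and diverging frequency. This is supported by simulations, see for instance \textsc{Jordan} and \textsc{Josserand} \cite{JJ}, and \textsc{Chatterjee} \cite{Cha} proved a statistical version for the microcanonical measures of discretized equations. For a single trajectory, the scenario means that $u(t)$ converges to the ground state weakly but not strongly in $H^1$. It thus requires a fixed amount of energy to leave every bounded set of frequencies forever. To our knowledge, no such trajectory was known for a Schr\"odinger equation on a torus with the usual Laplacian and a local autonomous nonlinearity.

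\smallskip

Rigorous results on energy transfer mostly concern the growth of $H^s$ norms with $s>1$, following the questions of \textsc{Bourgain} \cite{Bou96,Bou00}. For the cubic equation on $\T^2$, arbitrarily large finite growth is due to \textsc{Colliander}, \textsc{Keel}, \textsc{Staffilani}, \textsc{Takaoka} and \textsc{Tao} \cite{CKSTT}, see also \textsc{Guardia} and \textsc{Kaloshin} \cite{GK}. Unbounded orbits were obtained by \textsc{Hani} \cite{Hani} for truncated nonlinearities, and very recently by \textsc{Chen} \cite{Chen1,Chen2} for the cubic equation itself. In the constructions of \cite{Chen1,Chen2}, the energy carried by the successive transfers tends to zero, which is enough for the growth of higher norms. On the circle, let us mention the periodic exchanges between finitely many modes of \textsc{Gr\'ebert} and \textsc{Thomann} \cite{GT} and the polynomial upper bounds of \cite{BPTV}. Infinite cascades are also known for the non-dispersive Szeg\H{o} and half-wave equations \cite{GG,Chen3}.

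\smallskip

We show that relaxation does occur for \eqref{NLS} when $p$ is large, at every energy level. Near the constant $1$, the first nonlinear term in the Hamiltonian has the odd degree $p+1$. It does not shift the linear frequencies, and its resonances merge many waves into a single one, the lost mass being absorbed by the zero mode. We arrange an infinite sequence of such mergings, each of which doubles the frequency of the mode carrying the energy. The use of generations of modes in generic position comes from \cite{CKSTT}, and the resulting system resembles the dyadic models of turbulence \cite{KP}.

\smallskip

A first difficulty is arithmetic. In one dimension, the two resonance conditions leave no freedom for a single new mode, and the natural geometric chains produce unwanted resonances. We let each merging also consume many \emph{reservoir} modes of much lower frequency. These cost little in Sobolev norms and can be drawn at random on a sphere.

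\smallskip

The second difficulty is that nothing may be left behind. Any remainder at low frequencies would detune the later mergings, whose rates tend to zero. All the past mergings therefore have to go on forever, and we must control a number of coupled interactions which grows with time. Here the reservoirs help again. When they are numerous, they damp the perturbations of each interaction much faster than these are passed to its neighbours. This yields linear estimates which are uniform in time and allow us to solve the equation from $t=+\infty$.

\medskip

The article is divided as follows. Section \ref{sec:main} presents the resonant chain and our main result, Theorem \ref{thm}. The frequencies are constructed in Section \ref{sec:freq}. Section \ref{sec:chain} gathers the estimates on the chain and on its linearization, from which we deduce the theorem in Section \ref{sec:conv}.

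\smallskip

We identify a function of mean zero with its Fourier coefficients $(z_k)_{k\in\Z^*}$, and write $S(t)=e^{it\partial_x^2}$ and $\Pi$ for the projection which removes the mean. We write $A\asymp B$ when $A\lesssim B\lesssim A$. Unless stated otherwise, implicit constants may depend on $p$ and on the regularity $\sigma$, but not on time nor on the parameters $N$ and $\eps$ introduced below.

\section{Resonant chain and main result}\label{sec:main}

\subsection{Reduction around the ground state}

Let $M(u)=1$ and $\bar\mu=\int|u|\le1$. We have $(|u|^2-1)^{p+1}\ge-4(1-|u|)^2$, and the Poincar\'e inequality gives $\int(1-|u|)^2=2(1-\bar\mu)\le2(1-\bar\mu^2)\le2\int|\partial_xu|^2$. Hence
\[
E(u)\ge\Big(1-\frac8{p+1}\Big)\int_\T|\partial_xu|^2,
\]
which identifies the ground states for $p\ge8$. We look for a solution of the form $u=e^{i\vartheta(t)}(r+v)$, with $v$ small of mean zero and $r=(1-\|v\|_{L^2}^2)^{1/2}$. Setting $\mathcal F(v)=(|r+v|^2-1)^p(r+v)$, it is enough to solve
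\begin{equation}\label{eq:v}
i\partial_tv+\partial_x^2v=\Pi\mathcal F(v)+\vartheta'v,\qquad \vartheta'=-\frac1r\,\mathrm{Re}\int_\T\mathcal F(v).
\end{equation}
Indeed, the remaining equation $r'=\mathrm{Im}\int\mathcal F(v)$ follows by computing the derivative of $\|v\|_{L^2}^2$. Since $|r+v|^2-1=r(v+\bar v)+|v|^2-\|v\|_{L^2}^2$, the right hand side of the equation on $v$ is $\Pi(v+\bar v)^p$ plus a convergent series of terms of degree at least $p+1$.

We fix $\sigma\in(1,2)$ and use the norms
\[
\|z\|_\rho=\sum_k\Big(1+\frac{\rho|k|}N\Big)^\sigma|z_k|,\qquad 0\le\rho\le1,\quad N\ge1.
\]
These are algebra norms, invariant under $S(t)$ and complex conjugation. The vector field $\mathcal N(t,z)=-iS(-t)\Pi\big(S(t)z+\overline{S(t)z}\big)^p$ is $2\pi$-periodic in time, with average
\begin{equation}\label{eq:R}
R(z)_k=-i\sum z_{k_1}^{\iota_1}\cdots z_{k_p}^{\iota_p},\qquad k\in\Z^*,
\end{equation}
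where $z^+=z$, $z^-=\bar z$, and the sum runs over all signs and frequencies such that $\sum\iota_jk_j=k$ and $\sum\iota_jk_j^2=k^2$.

\begin{lemma}\label{lem:nf}
There exist $r_0>0$ and maps $B(t,w)$, $\mathcal E(t,w)$ such that $v=S(t)(w+B(t,w))$ solves \eqref{eq:v} whenever $w$ is a small solution of
\begin{equation}\label{eq:w}
w'=R(w)+\mathcal E(t,w).
\end{equation}
For $\|w\|_\rho,\|\tilde w\|_\rho\le r_1\le r_0$, we have $\|B(t,w)\|_\rho\lesssim r_1^p$, $\|\mathcal E(t,w)\|_\rho\lesssim r_1^{p+1}$ and $\|\mathcal E(t,w)-\mathcal E(t,\tilde w)\|_\rho\lesssim r_1^p\|w-\tilde w\|_\rho$, uniformly in $t$, $\rho$ and $N$.
\end{lemma}

\begin{proof}
The function $z=S(-t)v$ has to solve $z'=\mathcal N(t,z)+O(z^{p+1})$. The polynomial $B(t,w)=\int_0^t(\mathcal N(t',w)-R(w))\drm t'$ is periodic in $t$, and $z=w+B(t,w)$ turns the equation into
\[
(\mathrm{Id}+D_wB)w'=R(w)+\mathcal N(t,z)-\mathcal N(t,w)+O(z^{p+1}).
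\]
We invert $\mathrm{Id}+D_wB$ by a Neumann series. All the terms other than $R(w)$ have degree at least $\min(p+1,2p-1)=p+1$, and are bounded using only the algebra property.
\end{proof}

\subsection{The chain of resonances}

Let $c=p-10$, which is even. We use a set $\Lambda$ made of \emph{carriers} $h_l$ for $l\ge0$ and \emph{reservoir modes} $\gamma_{l,i}$ for $l\ge1$ and $1\le i\le c$. They satisfy
\begin{equation}\label{eq:res}
h_{l+1}=2h_l+8h_{l-1}+\sum_{i=1}^c\gamma_{l,i},\qquad h_{l+1}^2=2h_l^2+8h_{l-1}^2+\sum_{i=1}^c\gamma_{l,i}^2
\end{equation}
for $l\ge1$, so that the monomial
\[
m_l(z)=z_{h_l}^2\,z_{h_{l-1}}^8\,z_{\gamma_{l,1}}\cdots z_{\gamma_{l,c}}\,\overline{z_{h_{l+1}}}
\]
of degree $p+1$ is resonant. We say that $h_{l+1}$ and the $\gamma_{l,i}$ form the \emph{generation} $l$, the generation $0$ being $\{h_0,h_1\}$. A mode of generation $l$ only appears in monomials $m_{l'}$ with $l'\ge l$. We fix $\kappa\in(0,\frac14]$ such that $\sigma(1+\kappa)<2$.

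\begin{proposition}\label{prop:set}
Let $c$ be larger than an absolute constant. For every large integer $N$, there exist distinct nonzero integers $h_l,\gamma_{l,i}$ satisfying \eqref{eq:res}, with $|h_l|\asymp2^lN$, $2h_0^2\ge N^2$ and $|\gamma_{l,i}|\lesssim(2^lN)^{(1+\kappa)/2}$, such that the following holds for every summable $z$ supported in $\Lambda$.
\begin{enumerate}
\item[(a)] $R(z)$ is supported in $\Lambda$ and $R(z)_k=-iK\sum_l\partial_{\bar z_k}(m_l+\overline{m_l})$, where $K=p!/(2!\,8!)$.
\item[(b)] The differential $DR(z)$ preserves the sequences supported in $\Lambda$. There is a partition of $\Z^*\setminus\Lambda$, independent of $z$, into singletons and pairs $\{k,k'\}$ with $|k|\asymp|k'|$, such that $DR(z)$ acts on each of these blocks by a skew-Hermitian matrix.
\end{enumerate}
\end{proposition}

Let $\omega\in\{\pm i\}$ be such that $\omega^{p-1}=i$. We write $w(t)=\eps\omega\zeta(\tau)$, with a small amplitude $\eps$ and a slow time satisfying $\drm\tau=K\eps^{p-1}\drm t$. The resonant field becomes $\mathcal R(\zeta)=(K\omega)^{-1}R(\omega\zeta)$. As $m_l(\omega\zeta)=im_l(\zeta)$, we get on $\Lambda$ the system
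\begin{equation}\tag{RC}\label{RC}
\zeta_k'=\mathcal R(\zeta)_k=\sum_{l\ge1}\partial_{\bar\zeta_k}\big(m_l-\overline{m_l}\big)(\zeta),
\end{equation}
which preserves real sequences and does not depend on the values of the frequencies. Our solution follows a real solution of \eqref{RC} for all positive times.

\begin{theorem}\label{thm}
There exists $p_0$ with the following property. For every even $p\ge p_0$, every $E_0>0$ and every $\sigma\in(1,2)$, equation \eqref{NLS} has a solution $u\in C(\R_+;H^\sigma(\T))$ with $M(u)=1$ and $E(u)=E_0$ such that, for $t\ge2$ and $0<s\le\sigma$,
\[
\|u(t)-1\|_{L^\infty}\lesssim t^{-\frac1{p-1}}(\log t)^p\qquad\text{and}\qquad\big\||\partial_x|^su(t)\big\|_{L^2}\asymp t^{\frac{s-1}{p-1}},
\]
with constants depending on $p,\sigma,s$ and $E_0$. In particular, as $t\to+\infty$,
\[
u(t)\rightharpoonup1\ \text{ weakly in }H^1(\T)\qquad\text{and}\qquad\|\partial_xu(t)\|_{L^2}^2\to E_0,
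\]
so that $u(t_n)$ does not converge in $H^1(\T)$ along any sequence $t_n\to+\infty$.
\end{theorem}

\begin{remark}
The bounds for $s<1$ and $s>1$ show together that the energy is located at frequencies of order $t^{1/(p-1)}$. The theorem also holds on $\T^d$ for every $d\ge1$, by considering functions of one variable.
\end{remark}

\begin{remark}
The theorem gives particular solutions and says nothing about typical data. The flatness of the nonlinearity at $|u|=1$ is essential to the proof, which does not cover pure powers. We have not computed $p_0$, and the restriction $\sigma<2$ comes from the reservoirs and from the remainder $\mathcal E$.
\end{remark}

\section{Construction of the frequencies}\label{sec:freq}

In this section, $L^{a+}$ stands for a quantity bounded by $C_\epsilon L^{a+\epsilon}$ for every $\epsilon>0$, and similarly for $L^{a-}$ in lower bounds. We use two classical facts, see \cite{Gro}. A positive integer $n$ has at most $n^{0+}$ divisors and at most $n^{0+}$ representations by a given positive definite binary quadratic form. If $n\equiv3$ modulo $8$, it has at least $n^{\frac12-}$ representations as a sum of three squares, by the theorems of Gauss and Siegel.

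\subsection{Integer points on spheres}

\begin{lemma}\label{lem:count}
Let $r\ge3$ and let $b,Q$ be integers with $Q\lesssim L^2$. The system $\sum x_i=b$, $\sum x_i^2=Q$ has at most $L^{(r-3)+}$ solutions in $\Z^r$. If moreover $r\ge5$, $Q\asymp L^2$, $b=o(L)$ and $b\equiv Q$ modulo $2$, it has at least $L^{(r-3)-}$ solutions for large $L$.
\end{lemma}

\begin{proof}
For $r=3$ the system implies $(3x_3-b)^2+3(x_1-x_2)^2=6Q-2b^2$. The upper bound follows by fixing $r-3$ coordinates.

For the lower bound, choose $r-4$ coordinates smaller than a small multiple of $L$, in such a way that the sum $b'$ required from the four others is odd. There are $\gtrsim L^{r-4}$ choices. The required sum of squares $Q'$ is then odd, and $4Q'-b'^2\asymp L^2$ is congruent to $3$ modulo $8$. We conclude as in Cauchy's lemma on polygonal numbers. In a representation $4Q'-b'^2=y_1^2+y_2^2+y_3^2$ the $y_j$ are odd, and one of the two signs of $y_3$ makes $b'+y_1+y_2+y_3$ a multiple of $4$. The four numbers $\frac14(b'\pm y_1\pm y_2\pm y_3)$ with an even number of minus signs are then integers, with sum $b'$ and sum of squares $Q'$.
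\end{proof}

\subsection{A generic choice}

We regard the elements of $\Lambda$ as symbols to which we assign integer values. A \emph{pattern} is a finitely supported $\xi\in\Z^\Lambda$. We denote by $|\xi|$ its $\ell^1$ norm, by $(e_\sa)_{\sa\in\Lambda}$ the canonical basis, and set
\[
\Delta(\xi)=\sum_{\sa}\xi_\sa\,\sa,\qquad\Omega(\xi)=\sum_{\sa}\xi_\sa\,\sa^2,\qquad\nu_l=2e_{h_l}+8e_{h_{l-1}}+\sum_ie_{\gamma_{l,i}}-e_{h_{l+1}}.
\]
Thus $|\nu_l|=p+1$, and \eqref{eq:res} reads $\Delta(\nu_l)=\Omega(\nu_l)=0$. A pattern is \emph{reduced} if for each $l$ it vanishes on at least three of the $\gamma_{l,i}$.

\begin{lemma}\label{lem:generic}
For $N$ large, one can choose values satisfying \eqref{eq:res}, with
\[
h_l=(-2)^lN\big(1+O(N^{\kappa-1})\big)\qquad\text{and}\qquad|\gamma_{l,i}|\lesssim(2^lN)^{(1+\kappa)/2},
\]
such that for every reduced pattern with $0<|\xi|\le10p$,
\begin{enumerate}
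\item[(i)] $\Delta(\xi)\ne0$;
\item[(ii)] if $\Delta(\xi)^2=j\Omega(\xi)$ for an integer $1\le|j|\le10p$, then $\xi=je_\sa$ for some $\sa$;
\item[(iii)] if $\Delta(\xi)$ divides $\Omega(\xi)$, then $\xi$ is of the form $je_\sa$ or $j(e_\sa-e_\sbb)$;
\item[(iv)] if $2\Omega(\xi)-\Delta(\xi)^2$ is a square, then $\xi$ is of the form $e_\sa$ or $e_\sa+e_\sbb$, possibly with $\sa=\sbb$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N_l=2^lN$ and $h_l=(-1)^l(N_l-d_l)$, where the $d_l$ are independent and uniform among the integers of $[N_l^\kappa,2N_l^\kappa]$. Then
\begin{align*}
B_l&:=h_{l+1}-2h_l-8h_{l-1}=O(N_l^\kappa),\\
Q_l&:=h_{l+1}^2-2h_l^2-8h_{l-1}^2=4N_l(2d_{l-1}+d_l-d_{l+1})+O(N_l^{2\kappa}).
\end{align*}
As $2^{1-\kappa}+1-2^{1+\kappa}>\frac14$, we have $Q_l\asymp L_l^2$ with $L_l=N_l^{(1+\kappa)/2}$. Also $B_l\equiv Q_l$ modulo $2$. We draw $(\gamma_{l,i})_i$ uniformly among the solutions of \eqref{eq:res}, the symbols being revealed in the order $h_0,h_1,h_2,\gamma_{1,1},\dots,\gamma_{1,c},h_3,\gamma_{2,1},\dots$

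Fix a reduced pattern $\xi\neq0$. Let $x$ be the last symbol of its support and $l$ the generation of $x$, and write $\xi=qe_x+\xi^\circ$. The pattern $\xi^\circ$ is reduced, and we set $\Delta^\circ=\Delta(\xi^\circ)$ and $\Omega^\circ=\Omega(\xi^\circ)$. The value of $x$ lies in an interval of length $O(L)$, with $L=N_l^\kappa$ for a carrier and $L=L_l$ otherwise.

Suppose that we forbid $L^{\frac12+}$ values of $x$, depending on the values taken on the support of $\xi^\circ$. We claim that the forbidden event has probability $O(N_l^{-\kappa/4})$. This is clear for a carrier, which is independent of the previous symbols. Otherwise, $\xi$ involves $j\le c-3$ reservoir modes of generation $l$. By Lemma \ref{lem:count}, given $h_{l+1}$ and all the previous symbols, each value of this $j$-tuple has probability at most $L^{-j+}$. At most $L^{(j-\frac12)+}$ values are forbidden, which proves the claim.

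We now count the values of $x$ for which the negation of (i), or the assumption of (ii), (iii) or (iv), holds. All the integers involved are $O(N_l^2)$.
\begin{itemize}
\item The equation $qx+\Delta^\circ=0$ has at most one solution.
\item The equation $(qx+\Delta^\circ)^2=j(qx^2+\Omega^\circ)$ has at most two solutions, unless $q=j$ and $\Delta^\circ=0$.
\item If $qx+\Delta^\circ$ divides $qx^2+\Omega^\circ$, it divides $(\Delta^\circ)^2+q\Omega^\circ$. This leaves $N_l^{0+}$ values, unless $(\Delta^\circ)^2=-q\Omega^\circ$.
\item In (iv), we have $y^2=q(2-q)x^2-2q\Delta^\circ x+2\Omega^\circ-(\Delta^\circ)^2$ for some integer $y$. For $q\notin\{1,2\}$ this is an ellipse, with $N_l^{0+}$ integer points. For $q=1$ it reads $y^2-(x-\Delta^\circ)^2=2(\Omega^\circ-(\Delta^\circ)^2)$, with $N_l^{0+}$ solutions unless $(\Delta^\circ)^2=\Omega^\circ$. For $q=2$, two solutions satisfy $y_1^2-y_2^2=4\Delta^\circ(x_2-x_1)$. Unless $\Delta^\circ=0$, each nonzero difference $x_2-x_1$ thus occurs $N_l^{0+}$ times, and there are $L^{\frac12+}$ values of $x$.
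\end{itemize}
We forbid all these values, except in the listed degenerate cases. There are $O((l+1)^{10p})$ patterns for each $l$, and $\sum_l(l+1)^{10p}N_l^{-\kappa/4}$ tends to $0$ as $N\to\infty$. Hence some choice avoids all the forbidden events.

For this choice (i) holds, so $\Delta^\circ=0$ implies $\xi^\circ=0$. This gives (ii), and (iv) for $q=2$. By (ii), the identity $(\Delta^\circ)^2=-q\Omega^\circ$ implies $\xi^\circ\in\{0,-qe_\sbb\}$, which gives (iii). In the same way $(\Delta^\circ)^2=\Omega^\circ$ implies $\xi^\circ\in\{0,e_\sbb\}$, which gives (iv) for $q=1$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:set}}

The frequencies are nonzero and distinct by (i). Any pattern with $|\xi|\le p+1=c+11$ is equal to $\xi'$ or $\xi'\pm\nu_l$ with $\xi'$ reduced. Indeed, if $\xi$ has at least $c-2$ nonzero entries on the $\gamma_{l,i}$, then at most $13$ of them have modulus larger than one, so three of them have the same value $\pm1$, and $\xi$ has at most $13$ other nonzero entries. Note that $|\xi'|\le2p+2$, and that $\xi$ and $\xi'$ give the same values to $\Delta$ and $\Omega$. To a product of $n$ factors $z_{k_j}^{\iota_j}$ with $k_j\in\Lambda$, we associate $\xi=\sum\iota_je_{k_j}$. Then $|\xi|\le n$ and $|\xi|\equiv n$ modulo $2$.

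\smallskip

For a term of \eqref{eq:R}, we have $\Delta(\xi')=k\ne0$ and $\Omega(\xi')=k^2$, so $k\in\Lambda$ by (ii). The pattern $\xi-e_k$ then has odd norm at most $p+1$ and is cancelled by $\Delta$. By (i) it is equal to some $\pm\nu_l$, and no two factors can cancel in it. Counting the orderings of the factors gives (a).

\smallskip

A term of $(DR(z)e)_k$ contains one factor $e_{k'}$ or $\overline{e_{k'}}$, and $p-1$ factors in $\Lambda$. Their pattern $\xi$ has odd norm at most $p-1$, so $\xi'\ne0$. If the factor is $\overline{e_{k'}}$, then $k+k'=\Delta(\xi')$ and $k^2+k'^2=\Omega(\xi')$. Thus $2\Omega(\xi')-\Delta(\xi')^2=(k-k')^2$. By (iv), the pair $\{k,k'\}$ is $\{\sa,0\}$, which is excluded, or $\{\sa,\sbb\}\subset\Lambda$.

If the factor is $e_{k'}$, then $k-k'=\Delta(\xi')$ and $k^2-k'^2=\Omega(\xi')$. By (iii) we have $\xi'=j(e_\sa-e_\sbb)$, where we allow $\sbb=0$ with the convention $e_0=0$, and
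\[
2k=(1+j)\sa+(1-j)\sbb,\qquad2k'=(1-j)\sa+(1+j)\sbb.
\]
If $|j|=1$, then $k,k'\in\Lambda$. Suppose $|j|\ge2$. By (i), applied to patterns with at most four nonzero entries and norm at most $8p+8$, the integer $k$ determines the pattern $(1+j)e_\sa+(1-j)e_\sbb$. This pattern is not twice a basis vector, so $k\notin\Lambda$, and it determines $k'$. The same holds with $k$ and $k'$ exchanged. The pairs $\{k,k'\}$ obtained in this way are therefore disjoint subsets of $\Z^*\setminus\Lambda$.

It remains to compare $|k|$ and $|k'|$, which is immediate if $\sbb=0$. Otherwise $|\xi'|$ is even, so up to a global sign $\xi=\nu_l+j(e_\sa-e_\sbb)$ with $j\ge2$. The condition $|\xi|\le|\nu_l|-2$ forces $\sa=h_{l+1}$, $\sbb\in\{h_l,h_{l-1}\}$ and $j\le8$. Then $(2k/\sbb,2k'/\sbb)$ is close to $(-1-3j,-1+3j)$ or to $(5+3j,5-3j)$, and none of these numbers vanishes.

Finally, outside $\Lambda$ only the complex linear part of $DR(z)$ acts. It is the time average of $-ipS(-t)\Pi(S(t)z+\overline{S(t)z})^{p-1}S(t)$, which is skew-Hermitian. This proves (b). \qed

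\section{Estimates for the chain}\label{sec:chain}

In Sections \ref{sec:ref} and \ref{sec:period}, all implicit constants are absolute. In particular they do not depend on $c$, which will be taken large. We set
\[
\rho(\tau)=(1+\tau)^{-\frac1{p-1}},\qquad\Phi=\rho^2,\qquad\Phi_l=\min(4^{-l},\Phi),
\]
and recall that $p-1=c+9$.

\subsection{The reference solution}\label{sec:ref}

Let $W$ be the real solution of \eqref{RC} in $\ell^1$ with components $W_{h_k}=a_k$ and $W_{\gamma_{l,i}}=b_l$, starting from
\[
a_0^2=2,\qquad a_1=1,\qquad a_k=0\ \ (k\ge2),\qquad b_l=2^{-l},
\]
with $a_0>0$. Writing $G_l=a_l^2a_{l-1}^8b_l^c$, the equations are $b_l'=-a_l^2a_{l-1}^8b_l^{c-1}a_{l+1}$ and
\begin{equation}\label{eq:a}
a_k'=G_{k-1}-2a_ka_{k-1}^8b_k^ca_{k+1}-8a_k^7a_{k+1}^2b_{k+1}^ca_{k+2},
\end{equation}
where $b_0=b_{-1}=0$. As $G_l\ge0$, we have $a_k\ge0$ and $b_l>0$. With $I_k=a_k^2$, $F_l=b_l^2$ and $g_l=2m_l(W)=2G_la_{l+1}\ge0$, we get $F_l'=-g_l$ and $I_k'=g_{k-1}-2g_k-8g_{k+1}$. In view of the initial values,
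\begin{equation}\label{eq:MR}
I_k=2F_k+8F_{k+1}-F_{k-1}\qquad(k\ge0).
\end{equation}
Hence $F_l\le4^{-l}$ and $I_k\lesssim4^{-k}$, and $W$ is defined for all $\tau\ge0$. The next lemma says that the reservoir $l$ stays full until $\rho\approx2^{-l}$, and then decays like $\rho$.

\begin{lemma}\label{lem:ref}
Let $0<\eta\le\frac1{10}$ and $\delta=\eta/10$. For $c$ large enough depending on $\eta$, and all $l\ge1$ and $\tau\ge0$,
\begin{enumerate}
\item[(i)] $(1-\delta)\Phi_l\le F_l\le(1+\delta)\Phi_l$ and $I_{l-1},I_l,I_{l+1}\lesssim\Phi_l$;
\item[(ii)] $I_{l-1},I_l\ge\Phi/2$ if $\Phi\le\frac{11}{10}4^{-l}$, while $I_{l+1}\ge\eta\Phi/2$ if $\Phi\le(1-\eta)4^{-l}$, and $I_{l+1}\gtrsim\Phi$ if $\Phi\le\frac344^{-l}$;
\item[(iii)] $cg_l/F_l\gtrsim(1+\tau)^{-1}$ if $\Phi\le\frac344^{-l}$, and $cg_l/F_l\lesssim(1+\tau)^{-1}$ if $\Phi\le\frac134^{-l}$;
\item[(iv)] $a_{l+1}\lesssim\rho\min(1,2^{-l}/\rho)^p$ and $A_l:=\sum_{j\ge1}4^ja_{l+j}\lesssim4^{-l}\rho^{-1}\min(1,2^{-l}/\rho)^{p-2}$.
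\end{enumerate}
\end{lemma}

\begin{proof}
Let $[0,\tau_*]$ be the largest interval on which $F_l\le(1+\delta)\Phi$ for all $l$. On this interval, the upper bounds in (i) follow from \eqref{eq:MR}. We have
\begin{equation}\label{eq:power}
\big(F_l^{1-c/2}\big)'=(c-2)I_lI_{l-1}^4a_{l+1}\lesssim c\,\Phi^{11/2}
\end{equation}
and $\int_0^\tau\Phi^{11/2}\le2(1+\tau)\Phi^{11/2}=2\Phi^{1-c/2}$. Therefore
\begin{equation}\label{eq:lower}
F_l^{1-c/2}\lesssim c\,\Phi_l^{1-c/2},
\end{equation}
which gives the lower bound in (i) for large $c$. Then (ii) follows from \eqref{eq:MR}, through
\[
I_{l-1}\ge8F_l-(1+\delta)\Phi,\quad I_l\ge2F_l-(1+\delta)\Phi,\quad I_{l+1}\ge(1-\delta)\min(4^{-l},4\Phi)-(1+\delta)\Phi.
\]

Suppose that $\tau_*<\infty$ and let $\Phi_*=\Phi(\tau_*)$. Then $F_l(\tau_*)=(1+\delta)\Phi_*$ for some $l$, so $\Phi_*\le4^{-l}$. On the interval $[\frac{\tau_*-1}2,\tau_*]$, of length $\frac12\Phi_*^{-(c+9)/2}$, we have $\Phi\le\frac{11}{10}\Phi_*$ and $F_l\ge(1+\delta)\Phi_*$. By (ii), the integral of $G_l$ over this interval is $\gtrsim(1+\delta)^{c/2}\Phi_*^{1/2}$.

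If $\Phi_*\le\frac124^{-l}$, then $a_{l+1}\gtrsim\Phi_*^{1/2}$ there, so $F_l$ decreases by $\gtrsim(1+\delta)^{c/2}\Phi_*$. Otherwise $F_{l+1},F_{l+2}\le\Phi_*/2$, so the negative terms in the equation of $a_{l+1}$ are $O(2^{-c/2}G_l)$, and $a_{l+1}$ increases by $\gtrsim(1+\delta)^{c/2}\Phi_*^{1/2}$. Both conclusions contradict (i) for large $c$. Thus (i) and (ii) hold for all times.

If $\Phi\le\frac344^{-l}$, then $cg_l/F_l\asymp c\,\Phi^{11/2}F_l^{c/2-1}$, and \eqref{eq:lower} gives the lower bound in (iii). If $\Phi\le\frac134^{-l}$, the inequality in \eqref{eq:power} can be reversed on $[\frac{\tau-1}2,\tau]$. This yields $F_l^{1-c/2}\gtrsim c\,\Phi^{1-c/2}$ and the upper bound. Finally $a_{l+1}'\le G_l\lesssim2^{-lp}$ gives $a_{l+1}\lesssim(1+\tau)2^{-lp}=\rho(2^{-l}/\rho)^p$, and (iv) follows from (i) and a summation.
\end{proof}

\subsection{The linearized flow over one period}\label{sec:period}

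At a real point, the differential of \eqref{RC} is $e\mapsto\mathsf Ae+\mathsf B\bar e$ with $\mathsf A$ real antisymmetric and $\mathsf B$ real symmetric. With $J=\mathsf A+\mathsf B$ and $e=x+iy$, the linearized system along $W$ thus splits into
\[
x'=Jx,\qquad y'=-J^Ty.
\]
We have $J=\sum_lJ_l$, where the entries of $J_l$ are, up to sign, the second derivatives of the real monomial $m_l$. Let $\lambda_l$ be the norm of $J_l$ on $\ell^\infty$. Each mode appears in at most three monomials, so $\|J\|_{\ell^\infty\to\ell^\infty}\le3\sup_l\lambda_l$. Each row of $J_l$ has $c+3$ entries, and Lemma \ref{lem:ref} gives
\begin{equation}\label{eq:lambda}
\lambda_l\lesssim c\,2^{-l(p-1)},\qquad\lambda_l\lesssim\frac{cG_l}{b_l}\ \text{ if }\Phi\le\tfrac{11}{10}4^{-l},\qquad\lambda_l\lesssim\frac1{1+\tau}\ \text{ if }\Phi\le\tfrac134^{-l}.
\end{equation}
In particular $\|J\|_{\ell^\infty\to\ell^\infty}\le C(c)/(1+\tau)$, and for all $l$ and $\tau$,
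\begin{equation}\label{eq:dormant}
\int_0^\tau\sum_{l'\ge l}\lambda_{l'}\lesssim c\,\big(2^{-l}/\rho(\tau)\big)^{p-1}.
\end{equation}

For a real sequence $x$, we introduce the linearized actions $X_k=2a_kx_{h_k}$ and $Y_{l,i}=2b_lx_{\gamma_{l,i}}$. We denote by $Y_l$ the average of $Y_{l,i}$ over $i$, with $Y_0=Y_{-1}=0$. If $x'=Jx$ and $\dot g_l=2Dm_l(W)x$, then
\begin{equation}\label{eq:XY}
Y_{l,i}'=-\dot g_l,\qquad X_k'=\dot g_{k-1}-2\dot g_k-8\dot g_{k+1}.
\end{equation}
Hence the quantities
\[
\mu_k=X_k-2Y_k-8Y_{k+1}+Y_{k-1},\qquad\mu_{l,i}=Y_{l,i}-Y_l
\]
are conserved. Let $\mu$ be the supremum of their moduli. We define $\tau_n$ for $n\ge0$ by $\Phi(\tau_n)=\frac124^{-n}$, and call $[\tau_{n-1},\tau_n]$ the $n$-th \emph{period}. During this period $\rho\asymp2^{-n}$ and the $n$-th merging starts.

\begin{lemma}\label{lem:period}
There is an absolute constant $C_*$ such that for every $\theta\in(0,1)$ and $c$ large enough, the following holds for some $\Gamma\ge1$. Let $n\ge1$, let $x$ solve $x'=Jx$ in $\ell^\infty$ during the $n$-th period, and let $m=\|x(\tau_{n-1})\|_\infty$. Then
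\begin{equation}\label{eq:far}
\sup_{[\tau_{n-1},\tau_n]}\|x\|_\infty\le\Gamma m,\qquad\int_{\tau_{n-1}}^{\tau_n}\sum_{l'\ge l}\lambda_{l'}\le\frac{\theta^{l-n}}\Gamma\quad(l>n),
\end{equation}
and for every mode $k$ of generation at most $n$,
\begin{equation}\label{eq:near}
|x_k(\tau_n)|\le\theta m+C_*\Big(2^n\mu+\max_{l\in\{n+1,n+2\},\,i}|x_{\gamma_{l,i}}(\tau_{n-1})|\Big).
\end{equation}
\end{lemma}

\begin{proof}
The parameter $\eta$ of Lemma \ref{lem:ref} will be a small absolute constant, and $o(1)$ refers to $c\to\infty$. We cut the period at the times where $\Phi=(1\pm\eta)4^{-n}$.

\smallskip
\emph{The two outer intervals.} There we have $(1+\eta)4^{-j-1}\le\Phi\le(1-\eta)4^{-j}$, with $j=n-1$ on the first one and $j=n$ on the last one. By \eqref{eq:dormant}, the components of generation larger than $j$ vary by $o(1)\sup\|x\|_\infty$. For $l\le j$, we have
\[
Y_l'=-g_l\Big(\frac{cY_l}{2F_l}+\frac{X_l}{I_l}+\frac{4X_{l-1}}{I_{l-1}}+\frac{X_{l+1}}{2I_{l+1}}\Big).
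\]
Let $Z=\max_{l\le j}|Y_l|$, and let $U$ be the supremum of $\mu+|Y_{j+1}|+|Y_{j+2}|$ over the interval. We have $|X_k|\lesssim Z+U$ and $I_k\gtrsim\eta\Phi$ for $k\le j+1$, so
\[
Y_l'=-r_l\Big(Y_l+O\Big(\frac{Z+U}{\eta c}\Big)\Big),\qquad r_l=\frac{cg_l}{2F_l}>0.
\]
For large $c$, if $|Y_l|=Z\ge U$ then $|Y_l|'\le-r_lZ/2$. Consequently, for $\tau'\le\tau$ in the interval,
\begin{equation}\label{eq:damp}
Z(\tau)\le U+Z(\tau')\exp\Big(-\frac12\int_{\tau'}^\tau\min_{l\le j}r_l\Big).
\end{equation}
The components of generation at most $j$ are $O(\eta^{-1/2}2^n(Z+U))$. Let $m'$ be the norm of $x$ at the beginning of the interval. At that time $Z\lesssim2^{-n}m'$, and $U\lesssim2^{-n}(m'+o(1)\sup\|x\|_\infty)$. Absorbing the last term, we get $\sup\|x\|_\infty\lesssim\eta^{-1/2}m'$.

\smallskip
\emph{The middle interval.} Here we simply use Gronwall's lemma. The quantity $\log(1+\tau)$ increases by $O(\eta c)$, so $\int\sup_{l<n}\lambda_l\lesssim\eta c$ by \eqref{eq:lambda}. The indices $l>n$ contribute $o(1)$ by \eqref{eq:dormant}. Next, \eqref{eq:MR} gives $a_{n+1}^2\le4^{-n}-F_n\le2\eta4^{-n}$. The negative terms in the equation of $a_{n+1}$ are $O(2^{-(n+1)p})$, so their integral is $O(2^{-n}2^{-(p-1)/2})$. Hence $\int\lambda_n\lesssim c2^n\int G_n\lesssim c\sqrt\eta+o(1)$.

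\smallskip
\emph{Conclusion.} The first bound in \eqref{eq:far} holds with $\Gamma=C\eta^{-1}e^{Cc\sqrt\eta}$ and $C$ absolute. By \eqref{eq:dormant}, the integral in \eqref{eq:far} is $O(c\,2^{-(l-n)(p-1)/2})$. This gives the second bound if $C\sqrt\eta\le\frac14\log2$ and $c$ is large.

While $\Phi$ goes from $\frac344^{-n}$ to $\frac124^{-n}$, the quantity $\log(1+\tau)$ increases by $\gtrsim c$. By Lemma \ref{lem:ref}(iii), the exponential in \eqref{eq:damp} is then at most $e^{-c_0c}$ with $c_0>0$ absolute. We fix $\eta$ such that also $C\sqrt\eta\le c_0/2$, and obtain $Z(\tau_n)\le U+o(1)2^{-n}m$. By \eqref{eq:far}, the components $x_{\gamma_{l,i}}$ with $l>n$ vary by $o(1)m$ during the period. Since all the amplitudes of generation at most $n$ are $\gtrsim2^{-n}$ at time $\tau_n$, we get \eqref{eq:near}.
\end{proof}

We now fix $\theta=(40+8C_*)^{-1}$, and choose $p_0$ such that the previous statements hold for $p\ge p_0$. By Lemma \ref{lem:ref}(iv), we may also assume that
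\begin{equation}\label{eq:Al}
A_l(\tau)\le\theta^{l-n}b_l(\tau)\qquad\text{for }l>n\ge0\text{ and }\tau\le\tau_n.
\end{equation}
This choice of $p_0$ does not depend on $\sigma$. From now on, constants may again depend on $p$.

\begin{lemma}\label{lem:prop}
The propagator $P(\tau,\tau')$ of $x'=Jx$ satisfies $\|P(\tau,\tau')\|_{\ell^\infty\to\ell^\infty}\lesssim\rho(\tau')/\rho(\tau)$ for $\tau_0\le\tau'\le\tau$.
\end{lemma}

\begin{proof}
The propagator is uniformly bounded within a period, so we may assume that $\|x(\tau_j)\|_\infty\le1$ and bound $M_n=\|x(\tau_n)\|_\infty$ for $n\ge j$. The invariants satisfy $\mu\lesssim2^{-j}$. Suppose that $M_i\le A2^{i-j}$ for $j\le i<n$. By \eqref{eq:far}, up to time $\tau_n$ the components of generation $l>n$ are bounded by
\[
1+\sum_{i=j+1}^n\theta^{l-i}M_{i-1}\le1+2\theta A2^{n-j}.
\]
With \eqref{eq:near}, we get $M_n\le(C+(2+2C_*)\theta A)2^{n-j}$. This is at most $A2^{n-j}$ if $A$ is large.
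\end{proof}

\subsection{The linear equation with a forcing}

We write $\|\cdot\|_\tau$ for the norm $\|\cdot\|_{\rho(\tau)}$. During the $n$-th period, the weight of a mode of generation $l$ is $O(1+2^{(l-n)\sigma})$. We fix exponents such that
\begin{equation}\label{eq:exp}
\frac{\sigma+1}2<\beta<\sigma<\alpha<\min(2,2\beta-1).
\end{equation}

\begin{proposition}\label{prop:lin}
There is a real linear operator $\mathcal T$ which associates to each continuous $f$ on $[\tau_0,\infty)$ with $\|f(\tau)\|_\tau\le\rho^\alpha/(1+\tau)$ a solution $e=\mathcal Tf$ of
\[
e'=D\mathcal R(W)e+f
\]
such that $\|e(\tau)\|_\tau\lesssim\rho^\beta$, uniformly in $N$.
\end{proposition}

\begin{proof}
We have $\int_\tau^\infty\rho^a(1+\tau')^{-1}\drm\tau'=\frac{p-1}a\rho(\tau)^a$ for $a>0$, and $\|\cdot\|_\tau\le(\rho(\tau)/\rho(\tau'))^\sigma\|\cdot\|_{\tau'}$ for $\tau\le\tau'$. Since $\alpha>\sigma$, we get
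\begin{equation}\label{eq:int}
\int_\tau^\infty\|f(\tau')\|_\tau\,\drm\tau'\lesssim\rho(\tau)^\alpha\qquad\text{and}\qquad\sum_k\Big(\frac{|k|}N\Big)^\sigma\int_{\tau_0}^\infty|f_k|\lesssim1.
\end{equation}
By Proposition \ref{prop:set}, the equation splits into three parts.

\smallskip
\emph{Modes outside $\Lambda$.} The propagator is unitary on each block, and the weights are comparable within a block. We integrate from $+\infty$, and \eqref{eq:int} gives the bound $\rho^\alpha$.

\smallskip
\emph{Imaginary part on $\Lambda$.} We set $y(\tau)=-\int_\tau^\infty P(\tau',\tau)^T\,\mathrm{Im}f(\tau')\,\drm\tau'$, which solves $y'=-J^Ty+\mathrm{Im}f$. By Lemma \ref{lem:prop} and $\alpha>1$, we have $\|y(\tau)\|_{\ell^1}\lesssim\rho^\alpha$.

Let $\tau$ be in the $n$-th period and let $k$ have generation $l>n$. Then $|(J^Ty)_k|\lesssim2^{-l(p-1)}\rho^\alpha$, and an integration between $\tau$ and $\tau_{l-1}$ gives $|y_k(\tau)|\lesssim2^{-\alpha l}+\int_\tau^\infty|f_k|$. Summing with the weights, we obtain $\|y(\tau)\|_\tau\lesssim\rho^\alpha$.

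\smallskip
\emph{Real part on $\Lambda$.} We solve $x'=Jx+\mathrm{Re}f$ forward in time, with initial values chosen so that all the invariants vanish at infinity. Let $s_1=1$, $s_2=2$ and $s_j=2s_{j-1}+8s_{j-2}$, so that $0<s_j\le4^j$. Consider the linear forms
\[
\mathcal L_{l,i}(\tau)x=Y_{l,i}+\sum_{j\ge1}s_jX_{l+j}
\]
and their averages $\mathcal L_l$ over $i$. By \eqref{eq:XY} and the bound $|\dot g_l|\lesssim2^{-lp}\|x\|_\infty$, they are conserved when $f=0$, so $(\mathcal L_{l,i}x)'=\mathcal L_{l,i}\mathrm{Re}f$. Lemma \ref{lem:ref}(iv) gives $\int_{\tau_0}^\infty A_l\|f\|_{\ell^1}\lesssim2^{-(1+\alpha)l}$, whence
\begin{equation}\label{eq:Lf}
\int_\tau^\infty|\mathcal L_{l,i}\mathrm{Re}f|\lesssim2^{-l}\int_\tau^\infty|f_{\gamma_{l,i}}|+2^{-(1+\alpha)l}.
\end{equation}

We take $x_{h_k}(\tau_0)=0$ for $k\ge2$. We then choose $x_{\gamma_{l,i}}(\tau_0)$ such that $\mathcal L_{l,i}x\to0$ at infinity, and finally $x_{h_0}(\tau_0)$ and $x_{h_1}(\tau_0)$ such that $\mu_0,\mu_1\to0$. These values are linear in $f$, and uniformly bounded since $b_l(\tau_0)\asymp2^{-l}$. We have $\mu_k=(\mathcal L_{k-1}-2\mathcal L_k-8\mathcal L_{k+1})x$ for $k\ge2$, and $\mu_{l,i}=(\mathcal L_{l,i}-\mathcal L_l)x$. So all these quantities tend to $0$, and their derivatives are $O(\rho\|f\|_{\ell^1})$. Therefore
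\begin{equation}\label{eq:mu}
\mu(\tau)\lesssim\rho^{1+\alpha}.
\end{equation}

Let $M_n=\|x(\tau_n)\|_\infty$. During the $n$-th period, $x$ differs by $O(2^{-\alpha n})$ in $\ell^\infty$ from the solution of the homogeneous equation with the same value at $\tau_{n-1}$. For $l>n$ and $\tau_0\le\tau\le\tau_n$, the bounds \eqref{eq:Lf} and \eqref{eq:Al} for the reservoirs, and \eqref{eq:far} for the carriers, give
\begin{align}
|x_{\gamma_{l,i}}(\tau)|&\le C\int_\tau^\infty|f_{\gamma_{l,i}}|+C2^{-\alpha l}+\theta^{l-n}\|x(\tau)\|_\infty,\label{eq:xg}\\
|x_{h_{l+1}}(\tau)|&\le\int_{\tau_0}^\infty|f_{h_{l+1}}|+\sum_{j=1}^n\theta^{l-j}\big(M_{j-1}+C2^{-\alpha j}\big).\label{eq:xh}
\end{align}

Suppose that $M_j\le A2^{-\sigma j}$ for $j<n$, and recall that $2^\sigma\le4$. At time $\tau_n$, by \eqref{eq:int}, the right hand side of \eqref{eq:xg} is at most $C2^{-\sigma n}+\theta M_n$, and that of \eqref{eq:xh} is at most $(C+8\theta A)2^{-\sigma n}$. For the generations $l\le n$, we combine \eqref{eq:near}, \eqref{eq:mu} and \eqref{eq:xg} at time $\tau_{n-1}$. This gives the bound
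\[
C2^{-\alpha n}+(1+C_*)\theta M_{n-1}\le\big(C+4(1+C_*)\theta A\big)2^{-\sigma n}.
\]
By the choice of $\theta$, we get $M_n\le A2^{-\sigma n}$ if $A$ is large. Hence $\|x(\tau)\|_\infty\lesssim2^{-\sigma n}$ during the $n$-th period.

The $O(n)$ modes of generation at most $n$ thus contribute $O(n2^{-\sigma n})$ to $\|x(\tau)\|_\tau$. The other modes contribute $O(2^{-\sigma n})$, by \eqref{eq:xg}, \eqref{eq:xh}, \eqref{eq:int} and $4\theta<1$. As $\beta<\sigma$, this ends the proof.
\end{proof}

\section{Convergence to the ground state}\label{sec:conv}

We can now prove Theorem \ref{thm}. Let $\ell(\tau)=\log(2+\tau)$. Lemma \ref{lem:ref} and the sizes of the frequencies give
\begin{equation}\label{eq:W}
\|W(\tau)\|_\tau\lesssim\rho\,\ell.
\end{equation}
Indeed, during the $n$-th period the generations $l\le n$ contribute $O(n\rho)$. The later carriers contribute $O(\rho)$ by Lemma \ref{lem:ref}(iv). The later reservoirs contribute $O\big(\sum_{l>n}2^{-l}(1+\rho^\sigma2^{l\sigma(1+\kappa)/2})\big)=O(\rho)$, since $\sigma(1+\kappa)<2$.

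\smallskip

We set $\tau=\tau_0+K\eps^{p-1}t$ and $w=\eps\omega(W+e)$. Equation \eqref{eq:w} becomes $e'=D\mathcal R(W)e+f(e)$ with
\[
f(e)=\mathcal R(W+e)-\mathcal R(W)-D\mathcal R(W)e+(K\omega\eps^p)^{-1}\mathcal E\big(t,\eps\omega(W+e)\big).
\]
Consider the Banach space of continuous functions with finite norm $\|e\|_*=\sup_{\tau\ge\tau_0}\rho^{-\beta}\|e(\tau)\|_\tau$. Let $\|e\|_*,\|\tilde e\|_*\le r_1\le1$ and let $\eps$ be small. Using Lemma \ref{lem:nf}, \eqref{eq:W}, $\rho^{p-1}=(1+\tau)^{-1}$ and \eqref{eq:exp}, we get
\begin{align*}
\|f(e)\|_\tau&\lesssim(\rho\ell)^{p-2}r_1^2\rho^{2\beta}+\eps(\rho\ell)^{p+1}\lesssim(r_1^2+\eps)\frac{\rho^\alpha}{1+\tau},\\
\|f(e)-f(\tilde e)\|_\tau&\lesssim\big((\rho\ell)^{p-2}r_1\rho^\beta+\eps(\rho\ell)^p\big)\rho^\beta\|e-\tilde e\|_*\lesssim(r_1+\eps)\frac{\rho^\alpha}{1+\tau}\|e-\tilde e\|_*.
\end{align*}
By Proposition \ref{prop:lin}, there exist $C$ and $\eps_0>0$, \emph{independent of $N$}, such that $e\mapsto\mathcal Tf(e)$ is a contraction of the ball of radius $r_1=C\eps$ for every $\eps\le\eps_0$. Its fixed point gives, through Lemma \ref{lem:nf}, a solution of \eqref{eq:v} on $\R_+$ with values in $H^\sigma$, such that
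\begin{equation}\label{eq:final}
\|S(-t)v(t)-\eps\omega W(\tau)\|_\tau\lesssim\rho^\beta.
\end{equation}

From here on, constants may depend on $N$, $\eps$ and $s$, so that $\rho\asymp(1+t)^{-1/(p-1)}$. We have $\|v\|_{L^\infty}\lesssim\rho\ell$, and $|\vartheta'|\lesssim(\rho\ell)^p$ is integrable in time. We choose the primitive $\vartheta$ which vanishes at infinity, so $|\vartheta|\lesssim\rho\ell^p$. Then $u=e^{i\vartheta}(r+v)$ is a solution of \eqref{NLS} with mass one, and $\|u(t)-1\|_{L^\infty}\lesssim\rho\ell^p$.

\smallskip

Let $0<s\le\sigma$. During the $n$-th period with $n\ge2$, we have $a_{n-1}\asymp\rho$ and $|h_{n-1}|\asymp\rho^{-1}$. Summing the upper bounds of Lemma \ref{lem:ref} as for \eqref{eq:W}, we obtain
\[
\sum_k|k|^{2s}W_k^2\asymp\rho^{2-2s}.
\]
By \eqref{eq:final}, the norms $\||\partial_x|^su\|_{L^2}$ and $\eps\||\partial_x|^sW\|_{L^2}$ differ by $O(\rho^{\beta-s})$, which is negligible since $\beta>1$. This proves the two-sided bound for large times. It extends to all $t\ge2$ by continuity, because $u(t)$ is never constant.

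\smallskip

It remains to adjust the energy. The quantity $H_N=\sum_kk^2W_k^2$ is constant in time, since its derivative is the absolutely convergent sum $-\sum_lg_l\,\Omega(\nu_l)=0$. Its value at $\tau=0$ shows that $H_N\ge2h_0^2\ge N^2$. Taking $s=1$ above, we get $\|\partial_xu(t)\|_{L^2}^2\to\eps^2H_N$, while the potential energy tends to $0$. The conservation of energy thus gives $E(u)=\eps^2H_N$. Given $E_0>0$, we choose $N$ large enough for Proposition \ref{prop:set} and such that $E_0\le\eps_0^2N^2$, and we take $\eps=(E_0/H_N)^{1/2}\le\eps_0$.

Finally $u(t)$ is bounded in $H^1$ and converges uniformly to $1$, hence weakly in $H^1$. No subsequence converges strongly, since $\|\partial_xu(t)\|_{L^2}^2\to E_0>0$. \qed

\end{document}
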